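# Submatrices of Wigner matrices and a polylogarithmic versus linear quantum speedup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a partial Boolean function of $N$ bits that has quantum query complexity $O(\log^2N)$ and randomized query complexity $\Omega(N)$. We also obtain the separation $O(\log N)$ versus $\Omega(N/\log N)$, and a polylogarithmic versus linear separation in communication complexity.

### Introduction

The question of how large the gap between quantum and randomized query complexity can be goes back to [BFNR]. For fixed $t$, a $t$-query quantum algorithm on $N$ bits can be simulated with $O(N^{1-1/(2t)})$ classical queries, see [AA], [BGGS]. This leaves room for a decision problem that a quantum algorithm solves with polylogarithmically many queries, while a classical one has to read a positive fraction of the input. Aaronson and Ambainis [AA] proposed $k$-fold Forrelation as the extremal problem. The existence of a function with complexities $O(\log N)$ and $N/\mathrm{polylog}\,N$ appears as a hypothesis in [ABK].

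The strongest earlier results that we know of are those of Bansal and Sinha [BS] and of Sherstov, Storozhenko and Wu [SSW], which build on Tal [T]. They give a classical lower bound of about $N^{1-1/k}$ for a problem on which $\lceil k/2\rceil$ quantum queries have advantage $2^{-\Theta(k)}$. Bounded error then costs $2^{\Theta(k)}$ queries, so a polylogarithmic quantum budget yields only $N^{1-\Theta(1/\log\log N)}$. We improve this to $\Omega(N)$, and we prove the hypothesis of [ABK].

The idea comes from Borodin's work [B] on submatrices of Wigner matrices. A spectral statistic of degree $k$ is a sum over words, and passing to a submatrix restricts the alphabet. By Proposition 3 of [B], the $k$th Chebyshev statistics of a matrix and of its submatrix of relative size $\rho$ have limiting correlation $\rho^{k/2}$. This suggests that at logarithmic degree even a submatrix of linear size sees nothing. We hide a bit in words of logarithmic length, arrange that a classical algorithm sees only one alphabet, and prove geometric decay for the logarithm of the likelihood ratio. The bound holds for all alphabets and all values of the data, so adaptivity does not help. We use this mechanism from [B], but none of its theorems.

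The exponential loss in the quantum advantage needs a second ingredient. As in [A], [RT], [T], we round correlated Gaussian vectors, and as in [T] we use a random matrix and link the pairs into a chain. Each link loses a constant fraction of the amplitude. We average a bounded number of links that share their hidden signs. This creates an isolated singular value, and the loss can then be repaired at constant cost per link.

We do not achieve $O(\log N)$ and $\Omega(N)$ simultaneously. Our functions depend on a matrix chosen at random, and we prove nothing about $k$-fold Forrelation itself.

### Query complexity

A *partial function* of $N$ bits is a map $f:\mathcal D\to\{\pm1\}$ with $\mathcal D\subset\{\pm1\}^N$. We denote by $Q(f)$ and $R(f)$ the least number of queries to the bits of $x$ with which a quantum, respectively randomized, algorithm finds $f(x)$ with probability at least $2/3$ for every $x\in\mathcal D$.

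Below, $|\cdot|$ is the Euclidean norm of a vector, $\|\cdot\|$ is the operator norm, $\circ$ is the entrywise product, and $\mathbf 1=(1,\dots,1)$.

### Wigner matrices

Let $X$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent uniform signs, and set $U=X/(10\sqrt n)$. For $B\subset\{1,\dots,n\}$, write $U(B)$ for the principal submatrix indexed by $B$. The function
$$
\omega(\rho)=\sqrt{\rho\ln(e/\rho)}
$$
increases on $(0,1]$, with $\omega(1)=1$ and $\omega(\rho)\le2\rho^{1/4}$.

**Proposition 1.** *With positive probability, $\|U(B)\|\le\omega(|B|/n)$ for all nonempty $B$.*

We postpone the standard proof. For each $n$ we fix one such $U$, known to all algorithms. Note that $\|U\|\le1$.

### Chains of spiked matrices

Let $K\ge2$, let $\kappa=1/(400e)$, and let $D$ be the absolute constant from Proposition 2 below. An input $x$ consists of the $2KDn$ bits
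$$
x_{t,a},\ x'_{t,a}\in\{\pm1\}^n,\qquad 1\le t\le K,\quad 1\le a\le D.
$$
It defines the matrices
$$
A_t=\frac1{\kappa D}\sum_{a=1}^D\operatorname{diag}(x'_{t,a})\,U\,\operatorname{diag}(x_{t,a}).
$$
We call $x$ a *chain with sign* $b\in\{\pm1\}$ if there are unit vectors $v_0,\dots,v_K\in\mathbb R^n$ with
$$
v_0=\mathbf 1/\sqrt n,\qquad v_K=bv_0,\qquad \|A_t-v_tv_{t-1}^T\|\le\tfrac1{20}\quad(1\le t\le K).\tag{1}
$$
Formula (4) below shows that $x$ determines $b$. Let $f_{n,K}$ be the partial function that sends a chain to its sign.

### Random chains

Let $(z,z')\in\mathbb R^n\times\mathbb R^n$ be a centered Gaussian vector with covariance $\begin{pmatrix}I&U\\U&I\end{pmatrix}$. Given $(z,z')$, let $s,s'\in\{\pm1\}^n$ have independent coordinates with means $\frac12\sin z(i)$ and $\frac12\sin z'(i)$, respectively.

Take independent copies $(s_{t,a},s'_{t,a})$ of $(s,s')$ and independent uniform vectors $\sigma_1,\dots,\sigma_{K-1}\in\{\pm1\}^n$. Put $\sigma_0=\mathbf 1$ and $\sigma_K=b\mathbf 1$. Denote by $\mu_b$ the law of the input
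$$
x_{t,a}=\sigma_{t-1}\circ s_{t,a},\qquad x'_{t,a}=\sigma_t\circ s'_{t,a}.
$$

**Proposition 2.** *There is an absolute constant $D$ such that for all large $n$, an input with law $\mu_b$ is a chain with sign $b$ with probability at least $1-Ke^{-n}$.*

This proof is postponed as well.

### Main result

**Theorem 3.** *There is an absolute constant $C$ with the following properties.*

*(a) Whenever $C\le t\le\ln N$, there is a partial function $f$ of $N$ bits with*
$$
Q(f)\le t,\qquad R(f)\ge\frac{N^{1-C/t}}{Ct}.
$$
*In particular, one can have $Q(f)\le\ln N$ and $R(f)=\Omega(N/\ln N)$.*

*(b) For every $N\ge C$ there is a partial function $g$ of $N$ bits with*
$$
Q(g)\le C\ln^2N,\qquad R(g)\ge N/C.
$$

### Queries as submatrices

The $i$th *column* of an input is the list of the $2KD$ bits $x_{t,a}(i)$, $x'_{t,a}(i)$. Let $x(B)$ be the collection of columns indexed by $B$. It determines the submatrices $A_t(B)$. We write $\mu_b(x(B))$ for the probability of a given value of this collection.

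We derive Theorem 3 from the following statement.

**Theorem 3′.** *There is an absolute constant $C_0$ such that:*

*(i) If $C_0\|U(B)\|\le1$, then for every value of $x(B)$,*
$$
\left|\ln\frac{\mu_+(x(B))}{\mu_-(x(B))}\right|\le C_0|B|\,\bigl(C_0\|U(B)\|\bigr)^{K-1}.\tag{2}
$$

*(ii) $Q(f_{n,K})\le C_0K$.*

Let $n$ be large and $2\le K\le n$, and set
$$
m=(2C_0)^{-4}\,n^{1-8/(K-1)}.
$$
We claim that no randomized algorithm touching at most $m$ columns computes $f_{n,K}$.

We may assume that the algorithm reads each touched column in full, and that it respects the limit $m$ on all inputs. Fix its random choices. Every leaf of the resulting decision tree is an event that prescribes $x(B)$ for some $B$ with $|B|\le m$. By Proposition 1,
$$
C_0\|U(B)\|\le2C_0(m/n)^{1/4}=n^{-2/(K-1)},
$$
so the right side of (2) is at most $C_0/n$. Sum over the leaves and average over the random choices. The probabilities of the answer $+1$ under $\mu_+$ and $\mu_-$ then differ by a factor of at most $e^{C_0/n}$. For a correct algorithm, Proposition 2 makes the first at least $\frac23-o(1)$ and the second at most $\frac13+o(1)$. This proves the claim.

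In particular, $R(f_{n,K})>m$. Theorem 3(a) follows by taking $K=\lfloor t/C_0\rfloor$ and $n=\lfloor N/(2KD)\rfloor$, and ignoring the unused bits.

For Theorem 3(b) we use the coset coding of [OW] to make each column expensive to read. Put
$$
K=\lceil\ln N\rceil+1,\qquad \ell=2KD,\qquad n=\lfloor N/(5\ell)\rfloor,
$$
so that $m=\Omega(n)$. There is an $\ell\times5\ell$ matrix $H$ over $\mathbb F_2$ in which every nontrivial combination of rows has more than $\ell$ nonzero entries. Indeed, a uniformly random matrix fails with probability at most $2^{\ell-5\ell}\sum_{j\le\ell}\binom{5\ell}j\le2^{-4\ell+3.7\ell}<1$.

Identify signs with elements of $\mathbb F_2$. For $w_1,\dots,w_n\in\mathbb F_2^{5\ell}$, let $g(w_1,\dots,w_n)$ be the value of $f_{n,K}$ on the input with columns $Hw_1,\dots,Hw_n$, whenever that input is a chain. One query to the latter input is simulated exactly by $O(\ell)$ queries to the $w_i$. Hence $Q(g)=O(K\ell)=O(\ln^2N)$.

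Now let $w_i$ be uniform among the vectors that encode a given $i$th column. A nontrivial parity of at most $\ell$ of its bits does not lie in the row space of $H$, so it is unbiased. Thus any $\ell$ bits of $w_i$ are jointly uniform, whatever the column is.

Given a $q$-query algorithm for $g$, answer its first $\ell$ distinct queries to each $w_i$ by coin tosses. At the next query to $w_i$, read the $i$th column and sample the rest of $w_i$ from its conditional law. This computes $f_{n,K}$ while touching at most $q/\ell$ columns. By the claim, $q>m\ell=\Omega(N)$.

### Proof of Theorem 3′(i)

The lowest order moments of $\mu_b$ that depend on $b$ correspond to words $i_0i_1\dots i_K$:
$$
\mathbb E\prod_{t=1}^Kx_{t,a_t}(i_{t-1})\,x'_{t,a_t}(i_t)=b\prod_{t=1}^K\frac{\sinh U(i_{t-1},i_t)}{4e}.
$$
In $x(B)$ all letters come from $B$, which explains the form of (2). To control all orders at once, we integrate out the links one after another.

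Set $\eta=\|U(B)\|$. The restriction of $(z,z')$ to the indices in $B$ has covariance $(1-\eta)I+\Gamma$, where
$$
\Gamma=\begin{pmatrix}\eta I&U(B)\\U(B)&\eta I\end{pmatrix},\qquad 0\preceq\Gamma\preceq2\eta I.
$$
Write it as the sum of a white noise of variance $1-\eta$ and an independent vector $(\varphi,\varphi')=\Gamma^{1/2}\xi$, with $\xi$ standard Gaussian. Integrate out the white noise. Given $\xi$, the signs $s(i),s'(i)$ for $i\in B$ are then independent, with means $\theta\sin\varphi(i)$ and $\theta\sin\varphi'(i)$, where $\theta=\frac12e^{-(1-\eta)/2}\le\frac12$.

Do this for every pair $(t,a)$. Collect the $D$ Gaussian vectors of link $t$ into $\xi_t\in\mathbb R^M$, where $M=2D|B|$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^M$, and abbreviate
$$
r_{t,a}(i)=\theta\,x_{t,a}(i)\sin\varphi_{t,a}(i),\qquad r'_{t,a}(i)=\theta\,x'_{t,a}(i)\sin\varphi'_{t,a}(i).
$$
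Averaging over the hidden signs gives
$$
2^{KM}\mu_b(x(B))=\int\exp\Bigl(V_0(\xi_1)+\sum_{t=1}^{K-1}V_t(\xi_t,\xi_{t+1})+V_K(b\xi_K)\Bigr)\prod_{t=1}^K\gamma(d\xi_t),\tag{3}
$$
where
$$
V_0=\sum_{i\in B}\sum_a\ln\bigl(1+r_{1,a}(i)\bigr),\qquad V_K=\sum_{i\in B}\sum_a\ln\bigl(1+r'_{K,a}(i)\bigr),
$$
and, for $1\le t\le K-1$,
$$
V_t=\sum_{i\in B}\ln\Bigl(\frac12\sum_{\sigma=\pm1}\prod_a\bigl(1+\sigma r'_{t,a}(i)\bigr)\bigl(1+\sigma r_{t+1,a}(i)\bigr)\Bigr).
$$

We need two properties of these functions.

- For $1\le t\le K-1$ we have $V_t(-\xi,-\xi')=V_t(\xi,\xi')$, as one sees by replacing $\sigma$ with $-\sigma$.
- In each $V_t$, the summands for different $i$ depend on disjoint sets of at most $2D$ coordinates of $\varphi,\varphi'$. Their first and second derivatives in these coordinates are bounded in terms of $D$, because the arguments of the logarithms are at least $4^{-D}$. Since $\|\Gamma^{1/2}\|^2\le2\eta$, in the variables $\xi$ we get
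$$
\|\operatorname{Hess}V_t\|\le\varepsilon,\qquad|\nabla V_t|^2\le\varepsilon M,\qquad\varepsilon:=C_1\eta,
$$
with an absolute constant $C_1$. We take $C_0\ge8C_1$, so that $\varepsilon\le\frac18$.

Let $\mathcal H$ be the convex set of smooth Lipschitz functions $h$ on $\mathbb R^M$ with $\operatorname{Hess}h\preceq\frac14I$. For $1\le t\le K-1$ define
$$
(\mathcal T_th)(\xi')=\ln\int e^{h(\xi)+V_t(\xi,\xi')}\,\gamma(d\xi).
$$
Fix $h\in\mathcal H$ and $\xi'$, and consider the probability measure proportional to $e^{h+V_t(\cdot,\xi')}\gamma$. The Hessian of the logarithm of its Lebesgue density is at most $-\frac12I$. The Brascamp–Lieb inequality [BL] gives $\operatorname{Var}F\le2\,\mathbb E|\nabla F|^2$ for such a measure. Consequently
$$
|\operatorname{Cov}(F,G)|\le2\operatorname{Lip}(F)\operatorname{Lip}(G).
$$

Let $\partial$ denote the derivative in $\xi'$ along a unit vector. Then $\partial V_t$ is $\varepsilon$-Lipschitz in $\xi$, and
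$$
\partial\,\mathcal T_th=\mathbb E\,\partial V_t,\qquad
\partial^2\mathcal T_th=\mathbb E\,\partial^2V_t+\operatorname{Var}(\partial V_t)\le\varepsilon+2\varepsilon^2\le\tfrac14.
$$
Thus $\mathcal T_t$ maps $\mathcal H$ to itself, and $\operatorname{Lip}(\mathcal T_th)\le\sqrt M$.

For $h,\tilde h\in\mathcal H$, let $\operatorname{Cov}_\tau$ refer to the measure built from $\tau h+(1-\tau)\tilde h$. Then
$$
\partial(\mathcal T_th-\mathcal T_t\tilde h)=\int_0^1\operatorname{Cov}_\tau(h-\tilde h,\partial V_t)\,d\tau,
$$
and therefore
$$
\operatorname{Lip}(\mathcal T_th-\mathcal T_t\tilde h)\le2\varepsilon\operatorname{Lip}(h-\tilde h).
$$

Put $h_1=V_0$ and $h_{t+1}=\mathcal T_th_t$, and write $h^-(\xi)=h(-\xi)$. The evenness of $V_t$ gives $h_{t+1}^-=\mathcal T_t(h_t^-)$. Iterating the last inequality, we find
$$
\operatorname{Lip}(h_K-h_K^-)\le2\sqrt M\,(2\varepsilon)^{K-1}.
$$

The right side of (3) equals $\int e^{h_K(b\xi)+V_K(\xi)}\gamma(d\xi)$. Hence
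$$
\ln\frac{\mu_+(x(B))}{\mu_-(x(B))}=\int_0^1\mathbb E_\tau(h_K-h_K^-)\,d\tau,
$$
where $\mathbb E_\tau$ is taken under the measure proportional to $e^{\Phi}\gamma$, with $\Phi=\tau h_K+(1-\tau)h_K^-+V_K$. As $|\nabla\Phi|\le2\sqrt M$, integration by parts gives
$$
\mathbb E_\tau|\xi|^2=M+\mathbb E_\tau\langle\xi,\nabla\Phi\rangle\le M+2\sqrt M\,(\mathbb E_\tau|\xi|^2)^{1/2},
$$
so $\mathbb E_\tau|\xi|\le3\sqrt M$. Since $h_K-h_K^-$ vanishes at the origin, the left side of (2) is at most
$$
6M(2\varepsilon)^{K-1}=12D|B|\,(2C_1\eta)^{K-1}.\qquad\square
$$

### Proof of Theorem 3′(ii)

We use the tightness of the adversary bound [R], [LMRSS] in the following form. Let $f:\mathcal D\to\{\pm1\}$ be a partial function. Suppose that there are vectors $y_{x,j}$ with $\sum_j|y_{x,j}|^2\le c$ for all $x\in\mathcal D$, and
$$
\sum_{j:\,x_j\ne\tilde x_j}\langle y_{x,j},y_{\tilde x,j}\rangle=1\qquad\text{whenever }f(x)\ne f(\tilde x).
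$$
Then $Q(f)=O(c)$. In this section $x_j$ denotes the $j$th bit of the whole input.

We work with a matrix-valued form of this condition, which is a variant of the relative $\gamma_2$-norm of [LMRSS], [Be]. Let $\mathcal D$ be the set of chains, and let $T$ be a function on $\mathcal D$ with values in complex matrices. Put $\|T\|_\infty=\max_x\|T(x)\|$. Let $[T]$ be the infimum of those $c$ for which there are matrices $\alpha_j(x),\beta_j(x)$ satisfying
$$
T(x)-T(\tilde x)=\sum_{j:\,x_j\ne\tilde x_j}\alpha_j(x)^*\beta_j(\tilde x),
$$
$$
\sum_j\alpha_j(x)^*\alpha_j(x)\preceq cI,\qquad\sum_j\beta_j(x)^*\beta_j(x)\preceq cI
$$
for all $x,\tilde x\in\mathcal D$.

For $T=f$, take $y_{x,j}=\alpha_j(x)/\sqrt2$ when $f(x)=1$, and $y_{x,j}=\beta_j(x)/\sqrt2$ otherwise. This shows that $Q(f)=O([f])$.

Rescaling $\alpha$ against $\beta$ replaces two different bounds by their geometric mean. Stacking two factorizations gives one for the sum. So $[\,\cdot\,]$ is a seminorm, and it vanishes on constants. It obeys three further rules.

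- We have $[TS]\le[T]\,\|S\|_\infty+\|T\|_\infty[S]$, because
$$
T(x)S(x)-T(\tilde x)S(\tilde x)=\bigl(T(x)-T(\tilde x)\bigr)S(\tilde x)+T(x)\bigl(S(x)-S(\tilde x)\bigr).
$$
- We have $[T^{-1}]\le\|T^{-1}\|_\infty^2[T]$, because
$$
T(x)^{-1}-T(\tilde x)^{-1}=-T(x)^{-1}\bigl(T(x)-T(\tilde x)\bigr)T(\tilde x)^{-1}.
$$
- A diagonal matrix of distinct input bits has seminorm at most $2$. If $x_j$ sits in position $i$, take $\alpha_j=\sqrt2\,x_j\mathbf e_i^T$ and $\beta_j=\sqrt2\,\mathbf e_i^T$, where $\mathbf e_i$ is the coordinate vector.

Every $T$ is a polynomial in the bits, so $[T]$ is always finite. Being a seminorm on a finite-dimensional space, $[\,\cdot\,]$ satisfies the triangle inequality for integrals. The rules also give $[A_t],[A_t^T]\le4/\kappa$.

We now express $b$ as a product of $K$ contractions of bounded seminorm. By (1), the largest singular value of $A_t$ lies in $[0.95,1.05]$, and the others are at most $0.05$. For $1\le t\le K-1$, let $p_t$ be the top left singular vector of $A_t$. Its component orthogonal to $v_t$ has norm at most $0.05/0.95$, so we can choose its sign to have $\langle p_t,v_t\rangle\ge0.99$. Put $p_0=v_0$ and $p_K=v_K$.

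The projections $P_t=p_tp_t^T$ depend on $x$ only. Namely, $P_0=P_K=v_0v_0^T$, and
$$
P_t=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta-A_tA_t^T)^{-1}\,d\zeta,\qquad1\le t\le K-1.
$$
By (1) again, for $1\le t\le K$,
$$
F_t:=P_tA_tP_{t-1}=\lambda_t\,p_tp_{t-1}^T,\qquad\lambda_t=\langle p_t,A_tp_{t-1}\rangle\in[0.9,1.1].
$$
The factor $\lambda_t$ is removed by a second integral, with the principal branch of the square root:
$$
W_t:=\frac{F_t}{2\pi i}\oint_{|\zeta-1|=1/2}\zeta^{-1/2}(\zeta-F_t^TF_t)^{-1}\,d\zeta=p_tp_{t-1}^T.
$$
It follows that
$$
v_0^TW_K\cdots W_1v_0=\langle v_0,p_K\rangle=b.\tag{4}
$$

On the contour, both resolvents have norm at most $4$. The rules above therefore bound $[P_t]$, then $[F_t]$ and $[F_t^T]$, and then $[W_t]$ by absolute constants. Since $\|W_t\|_\infty=1$, the product rule applied to (4) gives
$$
[f_{n,K}]\le\sum_{t=1}^K[W_t]=O(K).\qquad\square
$$

### Proof of Proposition 1

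For a unit vector $u$, Hoeffding's inequality gives $\mathbb P(|u^TXu|>y)\le2e^{-y^2/4}$. If $|B|=k$, the unit sphere of $\mathbb R^B$ has a $\frac14$-net of size at most $9^k$, and $\|X(B)\|$ is at most twice the maximum of $|u^TXu|$ over this net. There are at most $(en/k)^k$ sets of size $k$. Taking $y^2=25k\ln(en/k)$, we bound the probability of failure by
$$
\sum_{k=1}^n2\cdot9^k(en/k)^{-21k/4}\le2\sum_{k\ge1}(9e^{-21/4})^k<1.\qquad\square
$$

### Proof of Proposition 2

Let $Y=\operatorname{diag}(s')\,U\operatorname{diag}(s)$, and let $\bar Y$ be the average of $D$ independent copies of $Y$. Given the hidden signs, $\kappa A_t$ has the law of $\operatorname{diag}(\sigma_t)\,\bar Y\operatorname{diag}(\sigma_{t-1})$. We take $v_t=\sigma_t/\sqrt n$ in (1). It then suffices to show that $\|\bar Y-\kappa v_0v_0^T\|\le\kappa/20$ with probability at least $1-e^{-n}$.

For standard Gaussian variables $g,g'$ with correlation $r$, we have $\mathbb E\sin g\sin g'=e^{-1}\sinh r$. All entries of $U$ have absolute value $r_n=1/(10\sqrt n)$. Hence
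$$
\mathbb EY=\frac{nr_n\sinh r_n}{4e}\,v_0v_0^T=(\kappa+o(1))\,v_0v_0^T.
$$
It remains to control the fluctuations, which we do in three steps.

*Step 1.* Suppose that a function $F(s,s')$ changes by at most $\Lambda\sqrt{d/n}$ when $d$ signs are flipped. We claim that for each $\delta>0$ and large $n$,
$$
\mathbb P(|F-\mathbb EF|>\delta)\le e^{-cn},\qquad c=c(\Lambda,\delta)>0.\tag{5}
$$
With $d$ the Hamming distance on $\{\pm1\}^{2n}$, set
$$
F_1(y)=\min_{\tilde y}\Bigl(F(\tilde y)+\frac{\Lambda^2d(y,\tilde y)}{\delta n}\Bigr).
$$
Then $0\le F-F_1\le\delta/4$, and one flip changes $F_1$ by at most $\Lambda^2/(\delta n)$. Given $(z,z')$, McDiarmid's inequality keeps $F_1$ within $\delta/4$ of its conditional mean, except with exponentially small probability.

Each partial derivative of that conditional mean in $(z,z')$ is at most $\Lambda^2/(\delta n)$ in absolute value, so it is $O(n^{-1/2})$-Lipschitz. The covariance of $(z,z')$ is at most $2I$. Gaussian concentration keeps the conditional mean within $\delta/4$ of $\mathbb EF_1$, again except with exponentially small probability. This proves (5).

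*Step 2.* We claim that for each $\epsilon>0$ there is $c'>0$ such that, for large $n$ and all unit vectors $u,w$,
$$
\mathbb P\bigl(|u^T(Y-\mathbb EY)w|>\epsilon\bigr)\le e^{-c'n}.\tag{6}
$$
Fix $\delta<\frac12$. Let $S$ and $S'$ be the sets of coordinates where $u$ and $w$, respectively, exceed $(\delta n)^{-1/2}$ in absolute value. Both have at most $\delta n$ elements. Let $u_0,w_0$ be obtained by setting those coordinates to zero, and let $\Pi_S,\Pi_{S'}$ be the coordinate projections. Then
$$
|u^TYw-u_0^TYw_0|\le\|U(S\cup S')\|+G+G',
$$
where
$$
G=|\Pi_SU(w_0\circ s)|,\qquad G'=|\Pi_{S'}U(u_0\circ s')|.
$$
The first term is at most $\omega(2\delta)$. Each of $s,s'$ is by itself uniform on $\{\pm1\}^n$, so $\mathbb EG^2$ and $\mathbb EG'^2$ are at most $\delta nr_n^2\le\delta$.

Step 1 applies to $u_0^TYw_0$, $G$ and $G'$ with $\Lambda=4/\sqrt\delta$. Outside an event of probability $3e^{-cn}$, we obtain
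$$
|u^T(Y-\mathbb EY)w|\le2\omega(2\delta)+4\sqrt\delta+3\delta.
$$
Taking $\delta$ small gives (6).

*Step 3.* The deviation in (6) never exceeds $2$. So $|u^T(\bar Y-\mathbb EY)w|>3\epsilon$ forces more than $\epsilon D$ of the copies to deviate by more than $\epsilon$. This has probability at most $2^De^{-c'\epsilon Dn}$. Letting $u$ and $w$ run over a $\frac14$-net of the sphere, we get
$$
\mathbb P\bigl(\|\bar Y-\mathbb EY\|>6\epsilon\bigr)\le81^n\,2^De^{-c'\epsilon Dn}.
$$
Choose $\epsilon=\kappa/200$, and then $D$ with $c'\epsilon D\ge6$. For large $n$ the right side is at most $e^{-n}$. $\square$

### Communication and total functions

Known reductions carry Theorem 3 to two other settings. There, [BS] and [SSW] obtained $O(\log N)$ versus $\Omega(N^{1-\epsilon})$ for communication, and the exponent $3-o(1)$ for total functions.

**Corollary 4.** *(a) There are two-party promise problems with $L$-bit inputs, for arbitrarily large $L$, whose bounded-error quantum communication complexity is $O(\log^3L)$ and whose randomized communication complexity is $\Omega(L)$.*

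*(b) There are total Boolean functions $h$ with $Q(h)\to\infty$ and $R(h)\ge Q(h)^3/\mathrm{polylog}\,Q(h)$.*

*Proof.* (a) Take $g$ from Theorem 3(b). Replace each of its $N$ bits by the inner product modulo 2 of two $k$-bit strings, one held by each party. Here $k$ is a sufficiently large constant multiple of $\log N$, and $L=Nk$.

The lifting theorem of [CFKMP] states that for any partial function $g$, this composition has randomized communication complexity $\Omega\bigl(k(R(g)-O(1))\bigr)$. In our case this is $\Omega(L)$. By [BCW], a quantum query is simulated with $O(k+\log N)$ qubits of communication, for a total of $O(\log^3L)$.

(b) It is proved in [ABK] that this conclusion follows from the existence of partial functions of $N$ bits with $Q=O(\log N)$ and $R\ge N/\mathrm{polylog}\,N$. Theorem 3(a) provides them. $\square$
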